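\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
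\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title[Blowup for the critical Schr\"odinger equation with noise]{Blowup from arbitrary data above the ground state for the mass-critical Schr\"odinger equation with conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing mass-critical Schr\"odinger equation on $\R^d$, $d\geq1$, with a real random potential that is white in time. We prove that every $H^1$ datum with more mass than the ground state blows up with positive probability, in an arbitrarily short time. The threshold is sharp, and $2d+2$ Brownian motions are enough. For this type of noise, blowup from arbitrary data was known only for mass-supercritical powers.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The focusing nonlinear Schr\"odinger equation
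\begin{equation}\label{NLS}
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad x\in\R^d,
\end{equation}
is the basic model for the collapse of wave packets. Its solutions conserve the mass $\|u\|^2$, where $\|\cdot\|$ is the $L^2$ norm, and the energy
\[
E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}.
\]
The dilations $D_\lambda u=\lambda^{-d/2}u(\cdot/\lambda)$ preserve the mass, and
\begin{equation}\label{scaling}
E(D_\lambda u)=\frac{\lambda^{-2}}2\int|\nabla u|^2-\frac{\lambda^{-d(p-1)/2}}{p+1}\int|u|^{p+1}.
\end{equation}
In the \emph{mass-supercritical} case $p>1+\frac4d$, every nonzero profile therefore has negative energy once it is sufficiently concentrated. In the \emph{mass-critical} case $p=1+\frac4d$, the sign of the energy does not depend on the scale. Let then $Q$ be the ground state, that is, the positive radial $H^1$ solution of $\Delta Q+Q^p=Q$, and put $M_*=\|Q\|^2$. Weinstein \cite{W} proved that
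\begin{equation}\label{GN}
\frac1{p+1}\int|u|^{p+1}\leq\frac12\Big(\frac{\|u\|^2}{M_*}\Big)^{2/d}\|\nabla u\|^2 .
\end{equation}
Thus solutions of mass less than $M_*$ are global. At every larger mass, some solutions blow up and others disperse. A random potential changes the shape of a solution but not its mass, and this leads to the question studied here:
\begin{center}
\emph{In a random potential, is mass above $M_*$ all that is needed for blowup?}
\end{center}
We show that the answer is yes, with positive probability.

\subsection{The Schr\"odinger equation with conservative noise}
We consider the Stratonovich equation
\begin{equation}\label{SNLS}
\begin{cases}
\,i\,du+(\Delta u+|u|^{p-1}u)\,dt=u\circ dW,\\
\,u(0)=u_0,
\end{cases}
\qquad W(t,x)=\sum_kV_k(x)\beta_k(t),
\end{equation}
where the $\beta_k$ are finitely or countably many independent real Brownian motions. This equation was proposed in \cite{Bang} as a model for thermal fluctuations in molecular monolayers, with the mass-critical exponents $d=2$, $p=3$. Throughout, we assume that $1<p<\infty$ and $(d-2)p\leq d+2$.

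\begin{assumption}\label{A1}
The functions $V_k$ are real and of class $C^2$, and
\[
\mathsf N:=\sup_{x\in\R^d}\sum_k\big(|V_k(x)|^2+|\nabla V_k(x)|^2+|\nabla^2V_k(x)|^2\big)<\infty .
\]
\end{assumption}

Some non-degeneracy is also needed, since for constant $V_k$ a phase factor reduces \eqref{SNLS} to \eqref{NLS}. We say that $\theta_n\to\theta$ \emph{boundedly} in $C^1_b(\R^d)$ if $\theta_n$ is bounded in $C^1_b$ and $(\theta_n,\nabla\theta_n)\to(\theta,\nabla\theta)$ pointwise. Let $\mathcal H$ be the smallest real subspace of $C^1_b$ that contains all $V_k$ and is closed under this convergence.

\begin{assumption}\label{A2}
There is a set $\Xi_0\subset\R^d$ that generates a dense subgroup of $\R^d$, such that $\xi\cdot\xi'>0$ for all $\xi,\xi'\in\Xi_0$, and $\cos(\xi\cdot x),\sin(\xi\cdot x)\in\mathcal H$ for all $\xi\in\Xi_0$.
\end{assumption}

This covers three kinds of noise.
\begin{itemize}
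\item[a)] \emph{Non-degenerate noise}: the closure in $C_b^1$ of the span of the $V_k$ contains $C_c^\infty$. One approximates plane waves by cutting them off.
\item[b)] \emph{Spatially homogeneous noise} whose spectral measure $\mu$ satisfies $\int(1+|\xi|^4)\,d\mu<\infty$ and has a support with nonempty interior. Here $\mathcal H$ contains all real functions $\int e^{i\xi\cdot x}f(\xi)\,\mu(d\xi)$ with $f\in L^2(\mu)$, and one lets $f$ concentrate at $\pm\xi$.
\item[c)] \emph{Noise with $2d+2$ modes} $\cos(\xi_j\cdot x)$, $\sin(\xi_j\cdot x)$, $0\leq j\leq d$. Take a basis $\xi_1,\dots,\xi_d$ with positive inner products and $\xi_0=\sum_j\alpha_j\xi_j$, where $1,\alpha_1,\dots,\alpha_d$ are positive and rationally independent.
\end{itemize}

\subsection{The main results}
Let $\Sigma=\{u\in H^1:xu\in L^2\}$, and define $q\geq2$ by $\frac2q=d(\frac12-\frac1{p+1})$. We start with the local theory. Results of this type go back to \cite{dBD03,BRZ16}. We include a short proof because our noise need not decay and $p$ may be energy-critical.

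\begin{theorem}\label{thm:LWP}
Under Assumption~\ref{A1}, for every $u_0\in H^1$ there are a stopping time $\tau^*(u_0)>0$ and a unique maximal mild solution of \eqref{SNLS} with paths in $C([0,\tau^*);H^1)\cap L^q_{loc}([0,\tau^*);W^{1,p+1})$. The solutions form a Markov family. There is $\eta=\eta(d,p)>0$ such that, almost surely on $\{\tau^*<\infty\}$,
\begin{equation}\label{criterion}
\sup_{t<\tau^*}\big\|(|u(t)|-L)_+\big\|_{L^{p+1}}\geq\eta\qquad\text{for every }L>0 .
\end{equation}
\end{theorem}

When $\tau^*<\infty$ we say that $u$ \emph{blows up}. If $(d-2)p<d+2$, and so in particular in the mass-critical case, \eqref{criterion} and Sobolev embedding show that $\|\nabla u(t)\|$ is then unbounded as $t\uparrow\tau^*$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\geq1$, and let Assumptions~\ref{A1} and~\ref{A2} hold.
\begin{itemize}
\item[i)] Let $p=1+\frac4d$ and $u_0\in H^1$. If $\|u_0\|>\|Q\|$, then
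\[
\PP\big(\tau^*(u_0)<T\big)>0\qquad\text{for every }T>0 .
\]
If $\|u_0\|<\|Q\|$, then $\tau^*(u_0)=\infty$ almost surely.
\item[ii)] Let $p>1+\frac4d$ and $(d-2)p\leq d+2$. Then $\PP(\tau^*(u_0)<T)>0$ for every nonzero $u_0\in\Sigma$ and every $T>0$.
\end{itemize}
\end{theorem}

\begin{remark}
The main point is the first assertion of i). It requires no symmetry, no finite variance, no upper bound on the mass and no smallness of the noise. The second assertion of i) is standard and is included to show that the threshold is sharp. Part ii) extends the theorem of \cite{dBD05} to noises of types b) and c), to all data in $\Sigma$, and to the energy-critical power.
\end{remark}

\begin{remark}
We do not treat the case $\|u_0\|=\|Q\|$. We also obtain neither the size of the probability nor the blowup rate.
\end{remark}

\subsection{On blowup induced by noise}
The closest earlier work is that of de Bouard and Debussche. They treated additive noise, which can supply mass, in \cite{dBD02}. In \cite{dBD05} they proved for \eqref{SNLS} that sufficiently regular and localized nonzero data blow up with positive probability in any short time, provided that the noise is non-degenerate and $p$ is mass-supercritical and energy-subcritical. Recently, Fan and Wang \cite{FW} gave a large deviation upper bound for this probability when $d=p=3$. For the energy-critical power, Millet and Roudenko \cite{MiR} proved blowup with positive probability for weak noise and a restricted class of data.

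For the mass-critical power, blowup has been constructed from specially prepared data. Fan, Su and Zhang \cite{FSZ} obtained solutions in the log-log regime, and Su and Zhang \cite{SZ} obtained solutions of minimal mass. To our knowledge, the critical counterpart of \cite{dBD05} has remained open. Noise that does not conserve mass can act in the opposite direction and prevent blowup with high probability \cite{BRZ17}.

\subsection{Brief history of blowup for the deterministic equation}
For $p\geq1+\frac4d$, the virial argument of Glassey \cite{G} shows that data in $\Sigma$ with negative energy blow up. Ogawa and Tsutsumi \cite{OT1,OT2} truncated the virial weight and so removed the finite variance condition for radial data and for the quintic equation on the line. In the critical case, blowup concentrates at least the mass $M_*$; see \cite{MT}. For mass slightly above $M_*$, Merle and Rapha\"el \cite{MR} analyzed negative energy solutions through modulation theory and a spectral property. Localized virial identities and local smoothing also appear in the recent description of the mass at the blowup time in \cite{Mass}.

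\subsection{Outline of the proof of Theorem~\ref{thm:main}}
We follow the scheme by which Glogi\'c, Hofmanov\'a and Luongo \cite{GHL} obtained blowup from arbitrary data for wave maps with additive noise, and which has roots in \cite{dBD02}. One finds an open set of data whose blowup survives the noise, shows by a control argument that the noise can carry any datum into that set, and restarts the equation there. For the mass-critical equation both steps need new arguments.

Section~\ref{sec:stable} deals with stability. Under \eqref{SNLS} the energy has a martingale part, and the obvious bound for its quadratic variation is $\int\|\nabla u\|^2dt$. If $p>1+\frac4d$, the virial identity has a favourable term that controls this quantity. If $p=1+\frac4d$ that term is absent, and the noise could make the energy positive just before the collapse. We replace the variance by a bounded functional that measures concentration at all points and at all scales below one. When there is a single bubble, the error of the Ogawa--Tsutsumi identity at each scale is absorbed by the good term at the next smaller scale. What remains controls the kinetic energy weighted by the squared distance to the bubble. Together with the total momentum, this bounds the quadratic variation of the energy.

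Section~\ref{sec:irred} deals with irreducibility. We prove that in the critical case the solution can come arbitrarily close in $H^1$, arbitrarily quickly, to any function of the same mass. Phases are generated by the saturation method of Duca and Nersesyan \cite{DN}. Large phases generate diffeomorphisms, and Moser's method \cite{Mo} then gives control in $L^2$. This idea is due to Beauchard and Pozzoli \cite{BP} for linear equations. We justify these limits for the nonlinear equation in $H^1$ with a modulated energy, in the spirit of \cite{Br}. Control in $L^2$ says nothing about the energy, and phases and diffeomorphisms cannot remove the zeros of $u_0$. To pass from $L^2$ to $H^1$, we let the equation evolve and use the pseudo-conformal law.

\subsection{Notation}
We write $\langle u,v\rangle=\Re\int\bar uv$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $F(u)=|u|^{p-1}u$. The ball with center $z$ and radius $r$ is $B(z,r)$, and $B_r=B(0,r)$. We fix a smooth nonincreasing function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The densities of mass and momentum are
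\[
\rho=|u|^2,\qquad j=j_u=\Im(\bar u\nabla u).
\]
For a real vector field $b$ we set, summing over repeated indices,
\begin{equation}\label{defT}
\cT_b(u)=2\int\partial_lb_m\Re(\partial_l\bar u\,\partial_mu)+\frac12\int\nabla\dv b\cdot\nabla\rho-\frac{p-1}{p+1}\int(\dv b)\,|u|^{p+1}.
\end{equation}

\section{Preliminaries}

\noindent Here we prove Theorem~\ref{thm:LWP}, derive the balance laws of \eqref{SNLS}, and recall two facts about \eqref{NLS}. Only Assumption~\ref{A1} is used until Section~\ref{sec:irred}.

\subsection{The stochastic equation: well-posedness and balance laws}
The It\^o form of \eqref{SNLS} is
\[
du=i(\Delta u+F(u))\,dt-\frac12\sum_kV_k^2u\,dt-i\sum_kV_ku\,d\beta_k,
\]
and mild solutions are defined by Duhamel's formula for $e^{it\Delta}$.

\begin{proof}[Proof of Theorem~\ref{thm:LWP}]
Let $r=p+1$ and $\mathcal X_T=C([0,T];L^2)\cap L^q(0,T;L^r)$. The pair $(q,r)$ satisfies the Strichartz estimates, including the endpoint case \cite{KT}. We also use their stochastic version \cite{BM},
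\[
\mathbb E\Big\|\sum_k\int_0^te^{i(t-s)\Delta}f_k\,d\beta_k\Big\|_{\mathcal X_T}^q\leq C\,\mathbb E\Big(\int_0^T\sum_k\|f_k\|^2ds\Big)^{q/2}.
\]
Its $L^q(0,T;L^r)$ part follows from Burkholder's inequality in $L^r$ at fixed $t$, Minkowski's inequality and the homogeneous Strichartz estimate.

For $L>0$ write $F=F_1+F_2$, where $F_1(z)=\min(|z|,2L)^{p-1}z$ is globally Lipschitz. Then $|F_2(z)|\leq C(|z|-L)_+^p$ and $|F_2'(z)|\leq C(|z|-L)_+^{p-1}$. The function $n_L(u)=\|(|u|-L)_+\|_{L^r}$ is $1$-Lipschitz on $L^r$. By H\"older's inequality, $\tilde F_2(u)=\chi(n_L(u)/\eta)F_2(u)$ satisfies
\[
\|\tilde F_2(u)-\tilde F_2(v)\|_{L^{r'}}\leq C\eta^{p-1}\|u-v\|_{L^r},\qquad\|\nabla\tilde F_2(u)\|_{L^{r'}}\leq C\eta^{p-1}\|\nabla u\|_{L^r},
\]
with $C$ independent of $L$. Fix $\eta$ small, and replace $F$ by $F_1+\tilde F_2$. For small $T$, depending on $L$ and $\mathsf N$ but not on $u_0$, the Duhamel map is a contraction on the adapted processes in $L^q(\Omega;\mathcal X_T)$. The gradients of the Picard iterates are bounded in the same space by $C\|u_0\|_{H^1}$. Iterating in time, we obtain a global solution $u_L$ of the truncated equation. It is continuous in $H^1$ by Duhamel's formula, and as an element of $L^q(\Omega;\mathcal X_T)$ it is Lipschitz in $u_0\in L^2$.

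Let $\tau_L$ be the first time at which $n_L(u_L)\geq\eta$. The same estimates, applied to stopped processes, show that any solution $u$ of \eqref{SNLS} equals $u_L$ as long as $n_L(u)<\eta$. Also, $n_L$ decreases to $0$ as $L\to\infty$, uniformly on compact subsets of $H^1$. Hence $\tau_L$ increases to a positive limit $\tau^*$, with $\tau_L<\tau^*$ whenever $\tau_L$ is finite, and the $u_L$ define the unique maximal solution. This gives \eqref{criterion}. The Markov property follows from uniqueness and the measurable dependence on $u_0$.
\end{proof}

\begin{lemma}\label{lem:laws}
Let $f\in C^1_b$ be real and let $b\in C^2_b$ be a real vector field. On $[0,\tau^*)$,
\begin{align}
\frac d{dt}\int f\rho&=2\int\nabla f\cdot j,\label{mass}\\
d\int b\cdot j&=\cT_b(u)\,dt-\sum_k\Big(\int\rho\,b\cdot\nabla V_k\Big)d\beta_k,\label{mom}\\
dE(u)&=\frac12\sum_k\Big(\int\rho|\nabla V_k|^2\Big)dt-\sum_k\Big(\int j\cdot\nabla V_k\Big)d\beta_k.\label{en}
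\end{align}
In particular, the mass is conserved. If $u_0\in\Sigma$, then $u\in C([0,\tau^*);\Sigma)$, and one may take $f=|x|^2$ and $b=x$.
\end{lemma}

\begin{proof}
These identities are well known; see \cite{dBD03,dBD05,BRZ16}. The noise terms can be read off from the map $u\mapsto e^{-i\beta V}u$. It fixes $\rho$, sends $j$ to $j-\beta\rho\nabla V$, and sends $E$ to $E-\beta\int j\cdot\nabla V+\frac{\beta^2}2\int\rho|\nabla V|^2$.

To justify the identities, apply It\^o's formula to a spatial mollification $u_\epsilon=J_\epsilon u$. Since $u$ is continuous in $H^1$, all terms pass to the limit directly, except for the following term in the energy:
\[
\big\langle\nabla u_\epsilon,i\nabla(J_\epsilon F(u)-F(u_\epsilon))\big\rangle-\big\langle F(u_\epsilon),iJ_\epsilon F(u)\big\rangle .
\]
Its time integral tends to zero. Indeed, locally in time $u_\epsilon\to u$ in $C_tL^r\cap L^2_tW^{1,r}$, and $\|u\|_{L^{2p}}^{2p}\leq C\|u\|_{L^r}^{2p-2}\|u\|_{W^{1,r}}^2$ by the Gagliardo--Nirenberg inequality. So $J_\epsilon F(u)$ and $F(u_\epsilon)$ both tend to $F(u)$ in $L^2_tW^{1,r'}\cap L^2_{t,x}$. The statement about $\Sigma$ follows by using $f=|x|^2/(1+\epsilon|x|^2)$ and $b=\frac12\nabla f$, and letting $\epsilon\to0$.
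\end{proof}

We write $N^E$ for the local martingale in \eqref{en}. For any continuous local martingale $N$ on $[0,\tau^*)$ with $N_0=0$, the maximal inequality for $\exp(2N-2\langle N\rangle)$ gives
\begin{equation}\label{expmart}
\PP\big(N_t>a+\langle N\rangle_t\text{ for some }t<\tau^*\big)\leq e^{-2a},\qquad a>0 .
\end{equation}

\subsection{The deterministic critical equation}
In this subsection $p=1+\frac4d$, and $\cS_t$ is the local flow of \eqref{NLS} on $H^1$. We use the following two results.
\begin{itemize}
\item[(D1)] \emph{Stability} (\cite[Theorem 3.7]{KV}, combined with persistence of $H^1$ regularity). Let $f,f_n\in H^1$, with $f_n$ bounded in $L^2$. Suppose that $\cS_tf$ exists on $[0,t_0]$ and that $e^{it\Delta}(f_n-f)\to0$ in $L^{p+1}([0,t_0]\times\R^d)$. Then $\cS_tf_n$ exists on $[0,t_0]$ for large $n$ and converges to $\cS_tf$ in that space. In particular, along a subsequence, $\cS_tf_n\to\cS_tf$ in $L^{p+1}(\R^d)$ for almost every $t$.
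\item[(D2)] \emph{The pseudo-conformal law} (\cite[Section 7.2]{Caz}). If $f\in\Sigma$, then for $t>0$ in the interval of existence we have $\cS_tf\in\Sigma$ and
\[
8t^2E\big(e^{-i|x|^2/4t}\cS_tf\big)=\|xf\|^2 .
\]
\end{itemize}

\begin{lemma}\label{lem:weak}
Suppose that $\cS_tf$ exists on $[0,t_0]$, and let $\eps>0$. If $\|u_0-f\|_{H^1}$ and $\mathsf N$ are small enough, then
\[
\PP\big(\tau^*(u_0)>t_0,\ \|u(t_0)-\cS_{t_0}f\|_{H^1}<\eps\big)>0 .
\]
\end{lemma}

\begin{proof}
Choose $L$ with $n_L(\cS_tf)<\eta/2$ on $[0,t_0]$. Let $u_0\to f$ and $\mathsf N\to0$. By the estimates in the proof of Theorem~\ref{thm:LWP}, $u_L$ tends to $\cS_tf$ in $L^q(\Omega;\mathcal X_{t_0})$ and is bounded in $L^q(\Omega;C([0,t_0];H^1))$. By interpolation it converges in $C([0,t_0];L^{p+1})$ in probability, so $\PP(\tau_L>t_0)\to1$. By \eqref{en}, $E(u(t_0))\to E(f)=E(\cS_{t_0}f)$ in probability. Hence the norms of the gradients converge as well, which gives convergence in $H^1$.
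\end{proof}

\section{Stable blowup for the stochastic Schr\"odinger equation}\label{sec:stable}

\noindent This section provides the open sets of blowup data.

\begin{theorem}\label{thm:stable}
Let Assumption~\ref{A1} hold, and let $T>0$.
\begin{itemize}
\item[i)] Let $p=1+\frac4d$ and $M_0>M_*$. There is an open set $\cO\subset H^1$, containing a function of mass $M_0$, such that $\PP(\tau^*(u_0)<T)\geq\frac12$ for all $u_0\in\cO$.
\item[ii)] Let $p>1+\frac4d$ and $0\neq f\in\Sigma$. There is an open set $\cO\subset\Sigma$, containing $D_\lambda f$ for some $\lambda>0$, on which the same bound holds.
\end{itemize}
\end{theorem}

Until Section~\ref{sec:super} we take $p=1+\frac4d$ and consider functions of mass at most $M=M_0+1$. Constants may depend on $d$, $M$ and $\mathsf N$. They never depend on the parameters $R,K,\kappa,\Lambda$ introduced below.

\subsection{A multiscale virial functional}
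Let $g(x)=\int_{|x|}^\infty2s\chi(s)\,ds$. This function is smooth, radially nonincreasing and supported in $\overline{B_2}$. It equals $g(0)-|x|^2$ on $B_1$, and $1\leq g(0)\leq4$. Since $\chi'\leq0$, the matrix $\nabla^2g+2I$ is nonnegative. It vanishes on $B_1$ and equals $2I$ outside $B_2$. For $\ell>0$ and $z\in\R^d$ put
\[
g_{\ell,z}=g\Big(\frac{\cdot-z}\ell\Big),\qquad m_\ell(z)=\int g_{\ell,z}\,\rho,\qquad\cV_\ell(z)=2\ell^2\,\cT_{\nabla g_{\ell,z}}(u).
\]
Insert $\nabla^2g=-2I+(\nabla^2g+2I)$ into \eqref{defT}. Because $d(p-1)=4$, the part $-2I$ contributes exactly $-16E(u)$. After an integration by parts in the middle term of \eqref{defT}, we obtain
\begin{equation}\label{OT}
\cV_\ell(z)\geq-16E(u)+8\int_{|x-z|>2\ell}|\nabla u|^2-C\int_{|x-z|>\ell}|u|^{p+1}-\frac C{\ell^2}\int_{\ell<|x-z|<2\ell}\rho .
\end{equation}
From \eqref{defT} and \eqref{GN} we also have the crude bound
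\begin{equation}\label{crude}
|\cV_\ell(z)|\leq C\big(\|\nabla u\|^2+\ell^{-1}\|\nabla u\|\big).
\end{equation}

Let $m_*=(g(0)-\frac18)M_*$, $\Theta(m)=(m-m_*)_+^3$ and $\ell_n=16^{-n}$. We define
\begin{align*}
\mathcal I(u)&=\sum_{n\geq0}\ell_n^{4-d}\int\Theta(m_{\ell_n}(z))\,dz,\\
\mathcal L(u)&=\sum_{n\geq0}\ell_n^{2-d}\int\Theta'(m_{\ell_n}(z))\,\cV_{\ell_n}(z)\,dz .
\end{align*}
The threshold in $\Theta$ selects the centers $z$ that are close to a bubble, so we will not have to follow its motion. Since $0\leq m_\ell\leq4M$ and $\int m_\ell\,dz\leq C\ell^d$,
\begin{equation}\label{bounded}
0\leq\mathcal I\leq C,\qquad 0\leq\omega_n:=\ell_n^{-d}\int\Theta'(m_{\ell_n})\,dz\leq C .
\end{equation}

\begin{lemma}\label{lem:convex}
Along a solution, $\mathcal I(u(t))$ is $C^1$ on $[0,\tau^*)$. Its derivative $\mathcal J$ satisfies $|\mathcal J|\leq C\|\nabla u\|$ and
\[
\mathcal J(t)\geq\mathcal J(0)+\int_0^t\mathcal L(u)\,ds+N^{\mathcal J}_t,
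\]
where $N^{\mathcal J}$ is a continuous martingale with $\langle N^{\mathcal J}\rangle_t\leq Ct$.
\end{lemma}

\begin{proof}
By \eqref{mass}, $m=m_\ell(z)$ is $C^1$ in time, and $\dot m=2\int\nabla g_{\ell,z}\cdot j$ is bounded by $C\ell^{-1}\|\nabla u\|$. By \eqref{mom},
\[
d\big(\Theta'(m)\dot m\big)=\Theta''(m)\dot m^2dt+\Theta'(m)\Big(\ell^{-2}\cV_\ell(z)\,dt-2\sum_k\Big(\int\rho\nabla g_{\ell,z}\cdot\nabla V_k\Big)d\beta_k\Big).
\]
The first term is nonnegative. The coefficients in the sum over $k$ have Euclidean norm at most $C\ell^{-1}$. Integrate in $z$, using the stochastic Fubini theorem, and sum over $\ell=\ell_n$ with the weights $\ell_n^{4-d}$. By \eqref{crude} and \eqref{bounded}, the series converge locally uniformly on $[0,\tau^*)$, and the martingale has coefficients of norm at most $C\sum_n\ell_n^3$.
\end{proof}

\subsection{Coercivity for a single bubble}
Let $R\geq6$. Fix a smooth $\zeta:\R^d\to[0,1]$ with $\zeta=0$ on $B_{3/4}$ and $\zeta=1$ outside $B_1$. Let $\mathcal F$ be the family of functions
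\[
g\Big(\frac xR\Big),\qquad\chi\Big(\frac{|x|}{2R}\Big),\qquad\zeta\Big(\frac xR\Big)\chi\Big(\frac{|x/R-y|}{\sqrt d}\Big)\quad(y\in\mathbb Z^d).
\]
Their supports have bounded overlap. We define
\[
\mathbf Y(u)=\Big(\int f\rho-M_*f(0)\Big)_{f\in\mathcal F},\qquad\cG(u)=\inf_{|z|\leq R/3}\int\min(1,|x-z|^2)\,|\nabla u|^2,
\]
and write $|\mathbf Y|$ for the Euclidean norm of the sequence $\mathbf Y$. If $|\mathbf Y|$ is small, then a mass close to $M_*$ lies near the origin, at the scale $R$, and the rest is thinly spread. The next inequality is the main estimate of the paper.

\begin{proposition}\label{prop:coercive}
There are $\eps_0,c,C>0$ such that, for all $R\geq6$ and $u\in H^1$ with $\|u\|^2\leq M$ and $|\mathbf Y(u)|\leq\eps_0$,
\begin{equation}\label{coercive}
\mathcal L(u)\geq c\big(\cG(u)+|E(u)|\big)-C\big(E(u)_++1\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $0<\eps\leq M_*/1000$, to be fixed in Step~3, and put $\eps_0=\eps/100$.

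\emph{Step 1: Finding the bubble.} We claim that there are $\gamma,A>0$, depending on $\eps$, with the following property. If $u\neq0$ and $E(u)\leq\gamma\|\nabla u\|^2$, then some ball $B_*=B(x_*,\varrho)$ of radius $\varrho=A/\|\nabla u\|$ carries mass at least $M_*-\eps$.

Take $\vartheta\in C_c^\infty(B_1)$ with $0\leq\vartheta\leq1$ and $\int\vartheta^{p+1}\geq(1-\gamma)\int\vartheta^2>0$. Apply \eqref{GN} to $\vartheta((\cdot-z)/\varrho)u$ and integrate in $z$. The cross term in the gradient integrates to zero. With $m=\sup_z\int_{B(z,\varrho)}\rho$ we find
\[
(1-\gamma)(1-2\gamma)\leq(m/M_*)^{2/d}\big(1+C_\gamma MA^{-2}\big).
\]
The claim follows by taking $\gamma$ small and then $A$ large.

If $E(u)>\gamma\|\nabla u\|^2$ or $\|\nabla u\|\leq8A$, then $\|\nabla u\|^2\leq C(E(u)_++1)$. In that case \eqref{coercive} holds, because $|\mathcal L|+\cG+|E|\leq C(\|\nabla u\|^2+1)$ by \eqref{crude} and \eqref{bounded}. So we may assume that $B_*$ exists and that $8\varrho<1$.

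The bound on $\mathbf Y$ gives $\int_{B_{2R}}\rho\leq M_*+\eps_0$, and $\int_{B\setminus B_R}\rho\leq\eps_0$ for every ball $B$ of radius $2$. It also gives
\[
\frac1{16}\int_{B_{2R}\setminus B_{R/4}}\rho\leq\int_{B_{2R}}\big(g(0)-g(x/R)\big)\rho\leq5\eps_0 .
\]
So a ball of radius $2$ has mass at most $81\eps_0$ outside $B_{R/4}$. Hence $B_*$ meets $B_{R/4}$, and $|x_*|\leq R/3$. In particular $B_*\subset B_{2R}$, and therefore
\begin{equation}\label{single}
\Big|\int_{B_*}\rho-M_*\Big|\leq\eps,\qquad\int_{B\setminus B_*}\rho\leq2\eps\quad\text{for every ball $B$ of radius $2$.}
\end{equation}

\emph{Step 2: One scale.} Let $n_*\geq0$ be the largest $n$ with $\ell_n\geq8\varrho$, and let $\ell=\ell_n$ with $n\leq n_*$. By \eqref{single},
\begin{align*}
m_\ell(z)&\geq\big(g(0)-\tfrac1{16}\big)(M_*-\eps)\geq m_*+\tfrac1{32}M_*&&\text{if }|z-x_*|\leq\ell/8,\\
m_\ell(z)&\leq\big(g(0)-\tfrac9{64}\big)(M_*+\eps)+8\eps\leq m_*&&\text{if }|z-x_*|\geq\ell/2 .
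\end{align*}
Thus $\omega_n\geq c_1$ for some $c_1=c_1(d)>0$, and $\Theta'(m_\ell)$ vanishes outside $B(x_*,\ell/2)$. Put
\[
G_n=\int_{|x-x_*|>4\ell_n}|\nabla u|^2,\qquad\mu_n=\int_{\ell_n/4<|x-x_*|\leq4\ell_n}\rho .
\]
Since $\ell_n/4=4\ell_{n+1}$, we have $\sum_n\mu_n\leq M$.

Summing the Gagliardo--Nirenberg inequality over cubes of diameter one gives
\[
\int|v|^{p+1}\leq C\sup_y\|v\|_{L^2(B(y,1))}^{4/d}\|v\|_{H^1}^2 .
\]
We apply this to $v=(1-\chi(4|x-x_*|/\ell))u$, which vanishes on $B_*$. By \eqref{single},
\[
\int_{|x-x_*|>\ell/2}|u|^{p+1}\leq C\eps^{2/d}\big(G_{n+1}+\ell^{-2}\mu_n+1\big).
\]
Now use \eqref{OT} for $|z-x_*|\leq\ell/2$. It shows that the $n$-th term of $\mathcal L$ is at least
\begin{equation}\label{onescale}
-16\ell_n^2\omega_nE(u)+\ell_n^2\big(8c_1G_n-C_1\eps^{2/d}G_{n+1}\big)-C(\mu_n+\ell_n^2),
\end{equation}
where $c_1$ and $C_1$ do not depend on $\eps$.

\emph{Step 3: Summation.} Fix $\eps$ so that $C_1\eps^{2/d}\leq c_1/64$. The middle term of \eqref{onescale} is then at least $8c_1\ell_n^2G_n-4c_1\ell_{n+1}^2G_{n+1}$, and the negative parts are absorbed when we sum over $n\leq n_*$, except for the last one.

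For $n>n_*$ we have $\ell_n\|\nabla u\|<8A$. Hence $\sum_{n>n_*}\ell_n^2G_n\leq CA^2$, which covers that last term. By \eqref{crude} and \eqref{bounded}, the terms of $\mathcal L$ with $n>n_*$ have total size at most $C(A^2+A)$. Altogether,
\[
\mathcal L(u)\geq16c_1E(u)_--CE(u)_++4c_1\sum_{n\geq0}\ell_n^2G_n-C .
\]
Finally, $\sum_n\ell_n^2\mathbf 1_{\{s>4\ell_n\}}\geq c\min(1,s^2)$ for $s>0$. As $|x_*|\leq R/3$, the last sum is at least $c\,\cG(u)$.
\end{proof}

\subsection{Control of the noise}
We now show that the noise can neither destroy the convexity of $\mathcal I$ nor create a second bubble before the solution blows up.

\begin{proposition}\label{prop:blowup}
For every $\kappa\geq1$ there are $\Lambda>0$ and $R\geq6$ such that the following holds for all large $K$. If
\begin{equation}\label{openset}
\|u_0\|^2<M,\qquad E(u_0)<-2K,\qquad\|\nabla u_0\|<\kappa\sqrt K,\qquad|\mathbf Y(u_0)|<\eps_0/2,
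\end{equation}
then $\PP(\tau^*(u_0)\leq\Lambda K^{-1/2})\geq\frac12$.
\end{proposition}

\begin{proof}
Put $T_K=\Lambda K^{-1/2}$. We choose $\Lambda$ first, then $R$, and then $K$, so $T_K$ is as small as we wish.

\emph{Step 1: The martingales.} By \eqref{mom} with constant $b$, the momentum $\Pi=\int j$ equals $\Pi(0)+N^\Pi$, where $N^\Pi$ is a martingale with quadratic variation at most $Ct$. Assumption~\ref{A1} gives
\[
\Big(\sum_k|\nabla V_k(x)-\nabla V_k(z)|^2\Big)^{1/2}\leq C\min(1,|x-z|).
\]
Write $\int j\cdot\nabla V_k=\Pi\cdot\nabla V_k(z)+\int j\cdot(\nabla V_k-\nabla V_k(z))$, apply the Minkowski and Cauchy--Schwarz inequalities, and minimize over $z$. This yields
\begin{equation}\label{QV}
d\langle N^E\rangle\leq C\big(|\Pi|^2+\cG(u)\big)\,dt .
\end{equation}

By \eqref{mass}, \eqref{mom} and bounded overlap, $\mathbf Y(u(t))$ is $C^1$, with $|\dot{\mathbf Y}|\leq CR^{-1}\|\nabla u\|$ and
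\[
d\dot{\mathbf Y}=\big(2\cT_{\nabla f}(u)\big)_{f\in\mathcal F}\,dt+dN^{\mathbf Y}.
\]
Here $N^{\mathbf Y}$ is a Hilbert space valued martingale. Its quadratic variation is at most $Ct$, because $\sum_f(\int_{\operatorname{supp}f}\rho)^2\leq C$. On $B_{3R/4}$ the first function of $\mathcal F$ has Hessian $-2R^{-2}I$, and all the others are constant. As in \eqref{OT}, it follows that
\begin{align}
\sum_{f\in\mathcal F}|\cT_{\nabla f}(u)|&\leq\frac C{R^2}\Big(|E(u)|+\int_{|x|>3R/4}\big(|\nabla u|^2+|u|^{p+1}+|u|^2\big)\Big)\notag\\
&\leq\frac C{R^2}\big(|E(u)|+\cG(u)+1\big).\label{driftY}
\end{align}
In the second line we applied \eqref{GN} to a cutoff of $u$ that vanishes on $B_{R/2}$, and used $\int_{|x|>R/2}|\nabla u|^2\leq\cG(u)$.

By Doob's inequality and \eqref{expmart}, with probability at least $1-CT_K-e^{-K}\geq\frac12$ we have
\[
|N^\Pi_t|+|N^{\mathcal J}_t|+|N^{\mathbf Y}_t|\leq1,\qquad N^E_t\leq K/2+\langle N^E\rangle_t
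\]
for all $t\leq T_K$ with $t<\tau^*$. From now on we work on this event and at such times.

\emph{Step 2: The bootstrap.} Let
\[
Z(t)=\int_0^t\big(\cG(u)+|E(u)|\big)\,ds .
\]
Since $|\Pi|^2\leq C\kappa^2K$, the relations \eqref{en} and \eqref{QV} give, for large $K$,
\begin{equation}\label{Eupper}
E(u(t))\leq-\tfrac32K+C\kappa^2KT_K+CZ(t)\leq-K+CZ(t).
\end{equation}
Hence $Z(t)\geq Kt-CT_KZ(t)$, and so
\begin{equation}\label{Zlower}
Z(t)\geq Kt/2 .
\end{equation}

Suppose that $|\mathbf Y|\leq\eps_0$ on $[0,t]$. By \eqref{Eupper} we have $E_+\leq CZ$. So Lemma~\ref{lem:convex} and Proposition~\ref{prop:coercive} give, for $s\leq t$,
\[
\mathcal J(s)\geq-C\kappa\sqrt K+cZ(s)-CT_K\big(Z(s)+1\big)-1\geq\tfrac c2Z(s)-C\kappa\sqrt K .
\]
We integrate in $s$ and use that $\mathcal I$ is bounded, to get
\begin{equation}\label{Zupper}
\int_0^tZ(s)\,ds\leq C_2(1+\kappa\Lambda).
\end{equation}
Fix $\Lambda$ with $\Lambda^2/4>C_2(1+\kappa\Lambda)$. Integrating the equation for $\dot{\mathbf Y}$ twice and using \eqref{driftY} and \eqref{Zupper}, we obtain
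\[
|\mathbf Y(u(t))|\leq\frac{\eps_0}2+\frac{C\kappa\Lambda}R+\frac{C(1+\kappa\Lambda)}{R^2}+T_K .
\]
For large $R$ and $K$ this is at most $3\eps_0/4$. By continuity, $|\mathbf Y|\leq\eps_0$ on all of $[0,T_K]\cap[0,\tau^*)$.

If $\tau^*>T_K$, then \eqref{Zupper} holds with $t=T_K$. But \eqref{Zlower} gives $\int_0^{T_K}Z\geq\Lambda^2/4$, which contradicts the choice of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable} i)]
The conditions \eqref{openset} define an open subset of $H^1$. It remains to show that, for arbitrarily large $K$, this set contains a function of mass $M_0$.

Since $E(Q)=0$, we have $E(\alpha Q)<0$ for $\alpha>1$. By density there is $\psi\in C_c^\infty$ with
\[
E(\psi)<0,\qquad M_*<\|\psi\|^2<\min(M_0,M_*+\eps_0/20).
\]
Let $\kappa^2=1+3\|\nabla\psi\|^2/|E(\psi)|$, and take $R$ from Proposition~\ref{prop:blowup}. Choose $w\in C_c^\infty(\R^d\setminus\overline{B_{4R}})$ of mass $M_0-\|\psi\|^2$ with
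\[
\sum_{f\in\mathcal F}\Big(\int f|w|^2\Big)^2<\frac{\eps_0^2}{16}.
\]
A large dilate of any test function of that mass that vanishes near the origin will do, since the sum is at most $CMR^d\|w\|_{L^\infty}^2$. For small $\lambda$, the function $D_\lambda\psi+w$ has mass $M_0$ and satisfies \eqref{openset} with $K=\lambda^{-2}|E(\psi)|/3$.
\end{proof}

\subsection{The supercritical case}\label{sec:super}
Here the variance is sufficient, as in \cite{dBD05}.

\begin{proof}[Proof of Theorem~\ref{thm:stable} ii)]
Let $\cO$ be the set of $u_0\in\Sigma$ with
\[
\|u_0\|<2\|f\|,\qquad\|xu_0\|<1,\qquad\|\nabla u_0\|^2<K,\qquad E(u_0)<-2K .
\]
By \eqref{scaling}, it contains $D_\lambda f$ if $\lambda$ is small and $K=|E(D_\lambda f)|/3$, and $K\to\infty$ as $\lambda\to0$. Put $\Gamma=\|xu\|^2$ and $\nu=2d(p-1)-8>0$. By Lemma~\ref{lem:laws}, $\dot\Gamma(0)\leq4\sqrt K$ and
\[
d\dot\Gamma=\big(4d(p-1)E(u)-\nu\|\nabla u\|^2\big)dt+dN^\Gamma,\qquad d\langle N^\Gamma\rangle\leq C\Gamma\,dt .
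\]
By \eqref{expmart}, for large $K$ the bounds $N^E\leq K/2+\langle N^E\rangle$ and $N^\Gamma\leq\sqrt K+\langle N^\Gamma\rangle$ hold on $[0,\tau^*)$ with probability at least $\frac12$. On this event, for $t\leq K^{-1/2}$ with $t<\tau^*$,
\[
E(u(t))\leq-K+C\int_0^t\|\nabla u\|^2ds .
\]
After integration in time, the last term is absorbed by the term with $\nu$. Therefore
\[
\Gamma(t)\leq1+5\sqrt K\,t-8Kt^2+CK^{-1}\sup_{[0,t]}\Gamma .
\]
This first gives $\Gamma\leq4$. If $\tau^*>K^{-1/2}$, it then gives $\Gamma(K^{-1/2})\leq-2+4C/K<0$, which is impossible.
\end{proof}

\section{Irreducibility of the stochastic Schr\"odinger equation}\label{sec:irred}

\noindent In this section both assumptions hold, and $X$ is either $H^1$ or $\Sigma$. For $u_0\in X$ and open $\cO\subset X$, put
\[
P_t(u_0,\cO)=\PP\big(\tau^*(u_0)>t,\ u(t)\in\cO\big).
\]

\begin{definition}
For open sets $\cN,\cO\subset X$, we write $\cN\to_T\cO$ if for every $v\in\cN$ there is a rational $t\in[0,T)$ with $P_t(v,\cO)>0$. The \emph{accessible set} $\cA(u_0)$ consists of all $w\in X$ such that, for every $T>0$ and every open $\cO\ni w$, there is an open $\cN\ni u_0$ with $\cN\to_T\cO$. A linear isomorphism $U$ of $X$ is \emph{admissible} if $Uv\in\cA(v)$ for all $v\in X$.
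\end{definition}

\begin{theorem}\label{thm:irred}
\leavevmode
\begin{itemize}
\item[i)] The dilations $D_\lambda$ are admissible.
\item[ii)] If $p=1+\frac4d$ and $X=H^1$, then $\cA(u_0)=\{w\in H^1:\|w\|=\|u_0\|\}$ for every $u_0\in H^1$.
\end{itemize}
\end{theorem}

We first record some formal properties. By the Markov property and the countability of the rationals, $\cN_1\to_T\cN_2\to_{T'}\cN_3$ implies $\cN_1\to_{T+T'}\cN_3$. Hence $w\in\cA(v)$ implies $\cA(w)\subset\cA(v)$. The set $\cA(v)$ is closed by definition. So admissibility is preserved by products and by strong limits.

If $U$ is admissible, then $U^{-1}\cO\to_T\cO$ for all $T$ and all open $\cO$. Consequently, for admissible $U_1,U_2$,
\begin{equation}\label{conj}
U_1\cN\to_TU_2^{-1}\cO\qquad\text{implies}\qquad\cN\to_{3T}\cO .
\end{equation}

\subsection{Continuity of the solution along fast controls}
Let $\varphi$ be a smooth real function on $[0,1]\times\R^d$, bounded with all its derivatives, and let $\theta\in C^1_b(\R^d)$ be real. For $a_0\in X$, the method of characteristics gives a solution $a\in C([0,1];X)\cap C^1([0,1];L^2)$ of
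\begin{equation}\label{transport}
\partial_sa=\mathcal B_\varphi a:=-2\nabla\varphi\cdot\nabla a-(\Delta\varphi)a-i\theta a,\qquad a(0)=a_0 .
\end{equation}
The operator $\mathcal B_\varphi$ is skew-symmetric. A direct computation shows that
\begin{equation}\label{ena}
\frac d{ds}E(a)=\mathcal R_\varphi(a):=-\cT_{\nabla\varphi}(a)-\int\nabla\theta\cdot j_a .
\end{equation}
Equation \eqref{transport} describes \eqref{SNLS} over a short time, once a large phase has been removed.

\begin{proposition}\label{prop:WKB}
For $\delta>0$, let $S_\delta$ be a smooth real function on $[0,\delta]\times\R^d$, bounded with all its derivatives, and let $h_\delta$ be a finite linear combination of the $V_k$. Suppose that
\[
\delta\big(\partial_tS_\delta+|\nabla S_\delta|^2+h_\delta\big)=\theta,
\]
and that $\varphi_\delta(s):=\delta S_\delta(\delta s)$ tends to $\varphi$ in $C([0,1];C^3_b)$ as $\delta\to0$. Then for every open $\cO\ni a(1)$ there is an open $\cN\ni a_0$ such that
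\[
P_\delta\big(e^{iS_\delta(0)}v_0,\ e^{iS_\delta(\delta)}\cO\big)>0\qquad\text{for all $v_0\in\cN$ and all small $\delta$.}
\]
\end{proposition}

\begin{proof}
By Girsanov's theorem there is a measure $\tilde\PP$, equivalent to $\PP$, under which $\tilde W=W-th_\delta$ has on $[0,\delta]$ the original law of $W$. Let $u$ be the solution with datum $e^{iS_\delta(0)}v_0$, and put $v(s)=e^{-iS_\delta(\delta s)}u(\delta s)$. Then, in $H^{-1}$,
\begin{equation}\label{eqv}
dv=\mathcal B_{\varphi_\delta}v\,ds+i\delta\big(\Delta v+F(v)\big)ds-iv\circ d\tilde W(\delta s).
\end{equation}
We have
\[
E(v)=E(u)-\int\nabla S_\delta\cdot j_u+\frac12\int|\nabla S_\delta|^2\rho,\qquad j_v=j_u-\rho\nabla S_\delta,
\]
and
\[
\cT_{\nabla S_\delta}(u)=\cT_{\nabla S_\delta}(v)+\int\nabla|\nabla S_\delta|^2\cdot(j_u+j_v).
\]
So Lemma~\ref{lem:laws}, with time-dependent test functions, yields
\begin{equation}\label{env}
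dE(v)=\mathcal R_{\varphi_\delta}(v)\,ds+\frac\delta2\sum_k\Big(\int\rho|\nabla V_k|^2\Big)ds-\int j_v\cdot\nabla d\tilde W(\delta s).
\end{equation}

Let $w=v-a$. For a small $\eta_1=\eta_1(d,p)$, let $s_*$ be the minimum of $1$ and the first time at which $\|w\|_{H^1}\geq\eta_1$. Before that time $n_L(u)\leq n_L(a)+C\eta_1\leq\eta/2$ for large $L$. Hence $\delta s_*<\tau^*$ by \eqref{criterion}. Below, $o(1)$ denotes a quantity whose supremum over $[0,s_*]$ tends to zero in $\tilde\PP$-probability as $\delta\to0$ and $v_0\to a_0$.

Pair \eqref{eqv} with $a$ and use \eqref{transport}. On $[0,s_*]$, $v$ is bounded in $H^1$, $\Delta v+F(v)$ is bounded in $H^{-1}$, and the martingale has quadratic variation $O(\delta)$. By skew-symmetry, $\langle v,a\rangle=\|a_0\|^2+o(1)$. The masses of $v$ and $a$ are conserved, so $\|w\|=o(1)$.

Since $w$ is bounded in $H^1$, the pairing of $\nabla w$ with functions in a compact subset of $L^2$ is also $o(1)$. For the same reason $\int|a|^p|w|=o(1)$. By Sobolev's inequality,
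\[
\int\big||v|^{p+1}-|a|^{p+1}\big|\leq C\int\big(|a|^p|w|+|w|^{p+1}\big)\leq C(d,p)\,\eta_1^{p-1}\|\nabla w\|^2+o(1).
\]
Expanding the quadratic terms, we conclude for small $\eta_1$ that
\[
E(v)-E(a)\geq\tfrac14\|\nabla w\|^2+o(1),\qquad|\mathcal R_{\varphi_\delta}(v)-\mathcal R_\varphi(a)|\leq C\|\nabla w\|^2+o(1).
\]
The last two terms of \eqref{env} contribute $o(1)$. Subtracting \eqref{ena} and applying Gronwall's lemma, we get $\|\nabla w\|=o(1)$. Hence $\tilde\PP(s_*=1)\to1$, and $v(1)\to a(1)$ in $H^1$ in $\tilde\PP$-probability.

If $X=\Sigma$, we also use
\[
\frac d{ds}\|xv\|^2=4\delta\int x\cdot j_v+4\int x\cdot\nabla\varphi_\delta\,|v|^2 .
\]
It shows that $\|xv\|$ is bounded. Comparing with the corresponding identity for $a$ gives $\|xv\|=\|xa\|+o(1)$. Together with $\|w\|=o(1)$, this implies $\|xw\|=o(1)$. In both cases the event in the statement has positive probability under $\tilde\PP$, and therefore under $\PP$.
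\end{proof}

\subsection{Phases and diffeomorphisms}
We apply Proposition~\ref{prop:WKB} three times, always with rational $\delta$. The algebra in the next proof is that of \cite{DN}.

\begin{lemma}\label{lem:phase}
Multiplication by $e^{i\theta}$ is admissible for every real $\theta\in C_c^\infty$.
\end{lemma}

\begin{proof}
Let $\cP$ be the set of real $\theta\in C^1_b$ such that $e^{-i\alpha\theta}$ is admissible for all $\alpha\geq0$. This is a convex cone. By dominated convergence it is closed under bounded convergence. Let $\cP_0=\cP\cap(-\cP)$.

Proposition~\ref{prop:WKB} with $S_\delta=0$ and $h_\delta=\pm\alpha V_k/\delta$ shows that $V_k\in\cP_0$. Thus $\mathcal H\subset\cP_0$. Next, let $\phi\in\cP_0$ be smooth with bounded derivatives. Take $S_\delta=(\alpha/\delta)^{1/2}\phi$ and $h_\delta=0$, so that $\varphi=0$ and $\theta=\alpha|\nabla\phi|^2$. Since $e^{\pm iS_\delta}$ are admissible, \eqref{conj} gives
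\[
|\nabla\phi|^2\in\cP .
\]

Let $\Xi$ be the set of $\xi\in\R^d$ such that $\cos(\xi\cdot x+c)\in\cP_0$ for all $c\in\R$. It is closed and contains $\Xi_0$. Let $0\neq\xi\in\Xi$, $\phi=\cos(\xi\cdot x+c)$ and $\tilde\phi=\sin(\xi\cdot x+c)$. Then $|\xi|^2=|\nabla\phi|^2+|\nabla\tilde\phi|^2\in\cP$. By periodicity of the exponential, all constants belong to $\cP$. Hence $-|\nabla\phi|^2=|\nabla\tilde\phi|^2-|\xi|^2\in\cP$. If $\xi'\in\Xi$ and $\phi'=\cos(\xi'\cdot x+c')$, it follows that
\[
\pm2(\xi\cdot\xi')\sin(\xi\cdot x+c)\sin(\xi'\cdot x+c')=|\nabla(\phi\pm\phi')|^2-|\nabla\phi|^2-|\nabla\phi'|^2\in\cP .
\]
So $\xi\pm\xi'\in\Xi$ whenever $\xi,\xi'\in\Xi$ and $\xi\cdot\xi'\neq0$.

Any two nonempty finite sums of elements of $\Xi_0$ have a positive inner product. Therefore $\Xi$ contains these sums and their differences, that is, the group generated by $\Xi_0$. By Assumption~\ref{A2}, $\Xi=\R^d$. Finally, every $\theta\in C_c^\infty$ is a bounded limit of finite Riemann sums of its Fourier integral.
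\end{proof}

For a diffeomorphism $\Phi$ of $\R^d$, define the unitary operator
\[
U_\Phi u=(u\circ\Phi^{-1})\,|\det\nabla\Phi^{-1}|^{1/2}.
\]
If $\Phi_s$ is the flow of $2\nabla\varphi$, then $U_{\Phi_s}a_0$ solves \eqref{transport} with $\theta=0$.

\begin{lemma}\label{lem:flow}
Let $\varphi\in C^\infty([0,1]\times\R^d)$ be real, with $\nabla^2\varphi$ and $\nabla^3\varphi$ bounded. If $\Phi$ is the time-one map of $2\nabla\varphi$, then $U_\Phi$ is admissible.
\end{lemma}

\begin{proof}
First let $\phi\in C_c^\infty$ with $|\nabla^2\phi|<\frac12$. The equation $\partial_s\psi+|\nabla\psi|^2=0$, $\psi(0)=\phi$, has a smooth compactly supported solution on $[0,1]$, and the flow of $2\nabla\psi$ is $\id+2s\nabla\phi$. Apply Proposition~\ref{prop:WKB} with $S_\delta(t)=\delta^{-1}\psi(t/\delta)$ and $h_\delta=\theta=0$. By Lemma~\ref{lem:phase} and \eqref{conj}, $U_{\id+2\nabla\phi}$ is admissible.

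If $\varphi$ has compact support, the Euler approximations $\Phi_n$ of $\Phi$ are compositions of such maps. They equal the identity outside a fixed ball and converge to $\Phi$ in $C^2$. So the $U_{\Phi_n}$ are uniformly bounded on $X$ and converge strongly to $U_\Phi$.

In general, replace $\varphi$ by $\chi(|x|/L)\varphi$. The second and third derivatives of these functions are bounded uniformly in $L\geq1$, so the resulting operators are uniformly bounded on $X$. On each compactly supported function they agree with $U_\Phi$ for large $L$. Hence they converge strongly to $U_\Phi$.
\end{proof}

Taking $\varphi=\frac14|x|^2\log\lambda$ proves Theorem~\ref{thm:irred} i).

\subsection{Approximate controllability in the energy space}
From now on $p=1+\frac4d$ and $X=H^1$. Scale invariance lets us run the deterministic flow in an arbitrarily short time.

\begin{lemma}\label{lem:NLSflow}
If $\cS_tf$ exists on $[0,t_0]$, then $\cS_{t_0}f\in\cA(f)$.
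\end{lemma}

\begin{proof}
If $u$ solves \eqref{SNLS} with datum $D_\lambda v$, then $D_\lambda^{-1}u(\lambda^2t)$ solves it with datum $v$, potentials $\lambda V_k(\lambda\,\cdot)$ and Brownian motions $\lambda^{-1}\beta_k(\lambda^2t)$. For $\lambda\leq1$, the constant in Assumption~\ref{A1} becomes at most $\lambda^2\mathsf N$. Let $\cO\ni\cS_{t_0}f$ be open and $T>0$. Choose $\lambda$ small, with $\lambda^2t_0$ rational and less than $T$. By Lemma~\ref{lem:weak}, $D_\lambda\cN\to_TD_\lambda\cO$ for some open $\cN\ni f$. Now apply \eqref{conj}.
\end{proof}

Call an operator \emph{local} if it is a finite product of operators from Lemmas~\ref{lem:phase} and~\ref{lem:flow} with compactly supported $\theta$ and $\varphi$. Local operators are admissible and preserve $\Sigma$. The next statement is deterministic.

\begin{proposition}\label{prop:control}
Let $w\in\Sigma$ and $\psi\in C_c^\infty$ satisfy $\|w\|=\|\psi\|>0$, and let $\eps>0$. There are local operators $U,U'$ and a time $t>0$ such that $\cS_tUw$ exists and
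\[
\|U'\cS_tUw-\psi\|_{H^1}<\eps .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Control in weighted $L^2$.} We construct local operators $U_n$ with
\begin{equation}\label{weighted}
\|\langle x\rangle(U_nw-\psi)\|\to0 .
\end{equation}
Let $\delta>0$ be small. Choose $L\geq1$ such that $B=B_L$ contains the support of $\psi$ and $\|\langle x\rangle w\|_{L^2(B^c)}<\delta$. Put $\alpha=\|w\|_{L^2(B)}/\|w\|$. We approximate moduli and arguments separately. This gives real $\theta_0,\theta_1\in C_c^\infty$, and smooth positive functions $\rho_0,\rho_1$ on $\overline B$ with equal integrals, such that
\[
\|w-\sqrt{\rho_0}\,e^{i\theta_0}\|_{L^2(B)}+\|\alpha\psi-\sqrt{\rho_1}\,e^{i\theta_1}\|_{L^2(B)}<\delta/L .
\]
Let $\rho_s=(1-s)\rho_0+s\rho_1$. Following Moser \cite{Mo}, let $\varphi(s)$ be the solution with mean zero of the Neumann problem
\[
2\dv(\rho_s\nabla\varphi)=\rho_0-\rho_1\quad\text{in }B,\qquad x\cdot\nabla\varphi=0\quad\text{on }\partial B .
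\]
It is smooth on $[0,1]\times\overline B$, and we extend it smoothly with support in $B_{2L}$. The time-one map $\Phi$ of $2\nabla\varphi$ preserves $B$ and transports $\rho_0$ to $\rho_1$, so $U_\Phi(\mathbf 1_B\sqrt{\rho_0})=\mathbf 1_B\sqrt{\rho_1}$. Outside $B$ it satisfies $|\Phi(x)|\leq2|x|$. As $U_\Phi$ is unitary,
\[
\big\|\langle x\rangle\big(e^{i\theta_1}U_\Phi e^{-i\theta_0}w-\alpha\psi\big)\big\|\leq4\delta .
\]
Since $\alpha\to1$ as $\delta\to0$, this proves \eqref{weighted}.

\emph{Step 2: Gaining a derivative.} Let $\cS_t\psi$ exist on $[0,t_0]$. By \eqref{weighted}, the Strichartz estimate and (D1), along a subsequence $\cS_tU_nw\to\cS_t\psi$ in $L^{p+1}$ for almost every $t\in(0,t_0)$. Fix such a $t$ with $\|\cS_t\psi-\psi\|_{H^1}<\eps/4$, and put
\[
y_n=e^{-i|x|^2/4t}\cS_tU_nw,\qquad y=e^{-i|x|^2/4t}\cS_t\psi .
\]
Then $y_n\to y$ in $L^{p+1}$ and $\|y_n\|=\|y\|$. By (D2) and \eqref{weighted}, $E(y_n)\to E(y)$. Hence $\|\nabla y_n\|\to\|\nabla y\|$, and $y_n\to y$ in $H^1$.

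Let $\vartheta_L=\chi(|x|/L)|x|^2/4t$. For $f\in\Sigma$, dominated convergence gives $e^{\pm i\vartheta_L}f\to e^{\pm i|x|^2/4t}f$ in $H^1$ as $L\to\infty$. We can therefore choose first $L$, then $n$, and then $L'$ so that each of the norms
\[
\|e^{i\vartheta_L}y-\cS_t\psi\|_{H^1},\qquad\|e^{i\vartheta_L}(y_n-y)\|_{H^1},\qquad\|e^{i\vartheta_L}(e^{-i\vartheta_{L'}}\cS_tU_nw-y_n)\|_{H^1}
\]
is less than $\eps/4$. Take $U=U_n$ and $U'=e^{i(\vartheta_L-\vartheta_{L'})}$.
\end{proof}

It remains to remove the assumption of finite variance. We do this by stretching the tail of $u_0$ until it no longer interacts with the rest. Write $f_n\rightsquigarrow f$ if $f_n,f\in H^1$, the sequence $f_n$ is bounded in $L^2$, and $\nabla f_n\to\nabla f$ in $L^2$. By \eqref{GN}, this implies convergence in $L^{p+1}$, hence in $H^1_{loc}$ and weakly in $L^2$. Local operators act as the identity outside a ball, so they preserve this convergence.

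\begin{lemma}\label{lem:tail}
Let $u_0\in H^1$ and $R>0$. There are $w_n\in\cA(u_0)$ and $w\in\Sigma$ such that $w_n\rightsquigarrow w$ and $\|w\|=\|u_0\|_{L^2(B_R)}$.
\end{lemma}

\begin{proof}
For $0\leq\epsilon\leq1$, let
\[
\Psi_\epsilon(x)=\big(\epsilon+R(1+|x|^4)^{-1/4}\big)x,\qquad w^\epsilon=(u_0\circ\Psi_\epsilon)\sqrt{J_\epsilon},
\]
where
\[
J_\epsilon=\det\nabla\Psi_\epsilon=\big(\epsilon+R(1+|x|^4)^{-5/4}\big)\big(\epsilon+R(1+|x|^4)^{-1/4}\big)^{d-1}.
\]
For $\epsilon>0$, the diffeomorphisms $(1-s)\,\id+s\Psi_\epsilon$ form the flow of a time-dependent radial vector field with bounded first and second derivatives. A radial field is a gradient. Lemma~\ref{lem:flow}, applied to the time-reversed field, shows that $w^\epsilon\in\cA(u_0)$.

The map $\Psi_0$ is a diffeomorphism of $\R^d$ onto $B_R$. So $w=w^0$ has the required mass, and $w^\epsilon\to w$ in $H^1_{loc}$ as $\epsilon\to0$. We have $|\nabla\Psi_\epsilon|\leq\epsilon+R/|x|$ and $|\nabla\log J_\epsilon|\leq(d+4)/|x|$. A change of variables gives
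\[
\|\nabla w^\epsilon\|_{L^2(|x|>L)}\leq C_R(\epsilon+L^{-1})\|u_0\|_{H^1},\qquad0\leq\epsilon\leq1 .
\]
Hence $w\in H^1$ and $w^{1/n}\rightsquigarrow w$. Finally,
\[
\|xw\|^2=\int_{B_R}\frac{|y|^2}{(R^4-|y|^4)^{1/2}}\,|u_0(y)|^2\,dy<\infty,
\]
because by the trace theorem the integrals of $|u_0|^2$ over the spheres $|y|=s$ are bounded for $R/2\leq s\leq R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irred} ii)]
One inclusion follows from conservation of mass. For the other we may assume $u_0\neq0$. Since $\cA(u_0)$ is closed, it suffices to show that it contains every $u_1\in C_c^\infty$ with $\|u_1\|=\|u_0\|$.

Let $\eps>0$, and take $w_n,w$ from Lemma~\ref{lem:tail}. Choose $R$ so large that $w\neq0$, that $\|u_0\|^2-\|w\|^2<\eps^2$, and that $\psi=\|w\|\,\|u_0\|^{-1}u_1$ is within $\eps$ of $u_1$ in $H^1$. By Proposition~\ref{prop:control} and continuity in time, there are local operators $U,U'$ such that
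\[
\|U'\cS_tUw-\psi\|_{H^1}<\eps
\]
for all $t$ in a compact interval $I\subset(0,\infty)$ of positive length.

We have $Uw_n\rightsquigarrow Uw$. By \eqref{GN}, $e^{it\Delta}(Uw_n-Uw)\to0$ in $L^{p+1}$, uniformly in $t$. So (D1) gives a subsequence and a time $t\in I$ with $\cS_tUw_n\to\cS_tUw$ in $L^{p+1}$. The energies are conserved, and they converge at time zero. Hence $\cS_tUw_n\rightsquigarrow\cS_tUw$, and so
\[
f_n:=U'\cS_tUw_n\rightsquigarrow f:=U'\cS_tUw .
\]
By Lemma~\ref{lem:NLSflow}, $f_n\in\cA(u_0)$. By weak convergence in $L^2$,
\[
\|f_n-f\|_{H^1}^2\to\|u_0\|^2-\|w\|^2<\eps^2 .
\]
Thus $u_1$ lies within $3\eps$ of $\cA(u_0)$. Since $\eps$ was arbitrary, $u_1\in\cA(u_0)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\noindent Fix $T>0$. For the first assertion of i), take $X=H^1$ and $M_0=\|u_0\|^2$. For ii), take $X=\Sigma$ and $f=u_0$. In both cases Theorem~\ref{thm:stable} gives an open set $\cO\subset X$ with
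\[
\PP\big(\tau^*(v)<T/2\big)\geq\tfrac12\qquad\text{for all }v\in\cO .
\]
By Theorem~\ref{thm:irred}, this set meets $\cA(u_0)$. So there is a deterministic time $t<T/2$ with $P_t(u_0,\cO)>0$. The Markov property at time $t$ yields
\[
\PP\big(\tau^*(u_0)<T\big)\geq\tfrac12P_t(u_0,\cO)>0 .
\]

Finally, let $p=1+\frac4d$ and $\|u_0\|<\|Q\|$. By \eqref{GN} and conservation of mass, $E(u(t))\geq c\|\nabla u(t)\|^2$ for some $c>0$. Let $\sigma_n$ be the first time at which $\|\nabla u\|\geq n$. By \eqref{criterion}, $\sigma_n<\tau^*$ on $\{\tau^*<\infty\}$. Taking expectations in \eqref{en} at time $T\wedge\sigma_n$, we obtain
\[
cn^2\,\PP(\sigma_n\leq T)\leq E(u_0)+\tfrac12\mathsf N\|u_0\|^2T .
\]
Letting $n\to\infty$ shows that $\PP(\tau^*\leq T)=0$ for every $T$. \qed

\end{document}
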